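\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{remark}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{coro}[defi]{Corollary}
\newtheorem{prop}[defi]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pa}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\cF}{\mathcal{F}}

\title[Aspherical manifolds, scalar curvature, and Pontryagin numbers]{Aspherical Manifolds of Zero Yamabe Invariant and Gromov's Pontryagin Number Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

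\begin{abstract}
In this article, we show that a scalar curvature lower bound and a volume upper bound give no control on the Pontryagin numbers of aspherical manifolds, with the possible exception of the signature. In every dimension $4k\geqslant 8$, each rational bordism class of signature zero has a positive multiple represented by a closed connected aspherical manifold that admits metrics with scalar curvature at least $-1$ and arbitrarily small volume. Hence Gromov's conjecture on Pontryagin numbers fails for every single Pontryagin number and for the A-hat genus, whatever function of the volume is allowed as a bound. The examples also have zero simplicial volume, and they determine the rational bordism classes of aspherical manifolds with amenable covers of small multiplicity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}

Under a two-sided bound on sectional curvature, Chern-Weil theory bounds every Pontryagin number of a closed manifold by a multiple of its volume. A lower bound on scalar curvature is too weak for this. Connected sums of many small K3 surfaces have scalar curvature at least $-1$, bounded volume, and arbitrarily large $\widehat A$-genus, see \cite[\S\,4]{MWYZ}. In these examples the topology sits in simply connected regions, which can be shrunk at no cost.

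One expects asphericity to rule out such behavior. Gromov's Characteristic Numbers Conjecture \cite[\S\,3.13]{Gr23} predicts that the Pontryagin numbers of a closed oriented aspherical Riemannian manifold $(M,g)$ of dimension $m$ satisfy
\begin{equation}\label{conj}
\Sc_g\geqslant-1\quad\Longrightarrow\quad |p_I(M)|\leqslant C_m\Vol(M,g).
\end{equation}
It accompanies his conjecture \cite{Gr86,Gr23} that the simplicial volume $\|M\|$ obeys the same inequality.

The positive results on \eqref{conj} concern the $\widehat A$-genus and need further geometric hypotheses. Ma-Wang-Yu-Zhu \cite{MWYZ} bounded it for spin manifolds in terms of scalar curvature, volume, and the Neumann isoperimetric constant. Ma-Yu \cite{MY}, whose article is our starting point, bounded the simplicial norms of the Poincar\'e duals of all components of the $\widehat A$-class. For aspherical manifolds, their bound involves either the injectivity radius of the universal covering or the isoperimetric constants of its unit balls.

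For the simplicial volume, such extra hypotheses have since been removed. Ma-Wang-Xie-Yu-Zhu \cite{MWXYZ1} proved its vanishing under positive scalar curvature when the universal covering is spin. Two preprints of OpenAI \cite{OA1,OA2} prove that positive scalar curvature forces rational inessentiality, and establish Gromov's inequality for $\|M\|$. The same deformation technique gives the vanishing of all higher $\widehat A$-genera under positive scalar curvature, again for spin universal covering \cite{MWXYZ2}. It is natural to ask whether \eqref{conj} holds as well, at least with some nonlinear function of the volume on the right.

In this article, we show that it does not. A single aspherical manifold with nonzero Pontryagin numbers can lose all of its volume while its scalar curvature stays above $-1$.

\subsection{Pontryagin numbers at zero volume}

We call a closed manifold \emph{scalar collapsible} if, for every $\varepsilon>0$, it has a Riemannian metric with $\Sc\geqslant-1$ and $\Vol\leqslant\varepsilon$. An open set $\Omega\subseteq M$ is \emph{amenable} if the image of $\pi_1(\Omega,x)$ in $\pi_1(M,x)$ is amenable for every $x\in\Omega$. Our main result is the following.

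\begin{theo}\label{main}
Let $m=4k\geqslant8$, and let $X$ be a closed oriented smooth $m$-manifold with $\sign(X)=0$. Then there are an integer $r\geqslant1$ and a closed connected oriented aspherical smooth $m$-manifold $M$ with the following properties.
\begin{enumerate}
\item $p_I(M)=r\,p_I(X)$ for every partition $I$ of $k$.
\item $M$ is scalar collapsible.
\item $M$ has a cover by amenable open sets of multiplicity at most $m$.
\end{enumerate}
\end{theo}

Property (2) says that the Yamabe invariant of $M$ is nonnegative. Aspherical manifolds carry no metric of positive scalar curvature \cite{OA1,MWXYZ2}, so this invariant is exactly zero. We do not use that fact.

\begin{coro}\label{cor}
Let $m=4k\geqslant8$, and let $\varphi$ be a rational linear combination of Pontryagin numbers of $m$-manifolds which is not a multiple of the signature. For all $\Lambda,\varepsilon>0$, there is a closed connected oriented aspherical Riemannian $m$-manifold $(M,g)$ such that
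\begin{equation}
\Sc_g\geqslant-1,\qquad \Vol(M,g)\leqslant\varepsilon,\qquad |\varphi(M)|\geqslant\Lambda .
\end{equation}
The manifold $M$ can be chosen independently of $\varepsilon$. This applies to $\varphi=p_I$ for every partition $I$ of $k$, and to $\varphi=\widehat A$.
\end{coro}

Dimension $8$ is the first in which there is a Pontryagin number other than a multiple of the signature. The case $\varphi=\widehat A$ shows that the injectivity radius in \cite[Theorem 1.1]{MY} and the isoperimetric constant in \cite[Theorem 1.2]{MY} cannot be dropped, even for aspherical manifolds.

We make no claim on whether scalar curvature and volume control the signature, or the Euler characteristic, which is also part of Gromov's conjecture. Both vanish on our examples.

\subsection{Commuting twists and reflections}

The proof has two steps. We first describe them in dimension $8$.

On $S^3\times S^3$, rotate each factor by an amount depending on the point of the other factor. This gives two diffeomorphisms whose supports meet only inside a ball. After replacing them by cones on this ball, they commute, and they define a flat topological bundle $Z$ over $T^2$. Its first Pontryagin class is a sum $a_1+a_2$ with $a_1a_2\neq0$. The balls form an aspherical piece $V\simeq T^2$ of $Z$. Outside $V$, at each point at least one of the two circles of $T^2$ acts, so all of the Pontryagin number is concentrated in $V$. This step is a version of Milnor's plumbing pairing \cite{Mi}, see Antonelli-Burghelea-Kahn \cite{ABK}. Twists with disjoint supports were used in the same way by Frenck-Reinhold \cite[Construction 2.1]{FR} to make explicit the bundles with nonzero $\widehat A$-genus of Hanke-Schick-Steimle \cite{HSS}.

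In the second step, we complete several copies of $V$ to a closed aspherical manifold. Davis's reflection trick \cite{Da83}, applied to $V$ itself, would make the Pontryagin numbers cancel. Relative hyperbolization \cite{DJW} keeps them, but adds pieces that cannot be expected to collapse. We apply the reflection trick twice, and only to the directions transverse to the circles. Every added piece is then a product with a circle, and can be collapsed. Each of the two twists commutes with an orientation-reversing involution, although neither involution commutes with both. These involutions allow us to attach all copies of $V$ with the same orientation.

\subsection{Amenable covers}

By Gromov's vanishing theorem \cite{Gr82}, property (3) implies $\|M\|=0$. By L\"oh-Moraschini-Sauer \cite{LMS}, it also implies that the integral foliated simplicial volume of $M$ vanishes. Sauer \cite{Sa} proved that a closed aspherical manifold with such a cover has vanishing $L^2$-Betti numbers, and hence zero signature by Atiyah's $L^2$-index theorem \cite{At}. Combined with Theorem \ref{main}, this gives a complete answer for amenable covers.

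\begin{theo}\label{amen}
Let $m=4k\geqslant8$. A class in $\Omega^{\mathrm{SO}}_m\otimes\QQ$ has a positive multiple represented by a closed connected aspherical manifold with an amenable open cover of multiplicity at most $m$ if and only if its signature is zero.
\end{theo}

In particular, there are closed aspherical manifolds with zero simplicial volume and nonzero Pontryagin numbers, and therefore with positive minimal volume.

Our fundamental groups are assembled from groups with nontrivial centre. When the whole group has nontrivial centre, Hebestreit-Land-L\"uck-Randal-Williams \cite{HLLR} proved, under hypotheses involving the block Borel and Burghelea conjectures, that all Pontryagin numbers vanish. Bustamante \cite{Bu} showed that Stiefel-Whitney numbers need not vanish in that case.

\subsection{Organization of the article}

In \S\,\ref{S2}, we collect what we need on scalar collapse. In \S\,\ref{S3}, we define the model bundles, state three propositions about them, and deduce Theorem \ref{main} and Corollary \ref{cor}. In \S\,\ref{S4}, we smooth the models and show that they are scalar collapsible. In \S\,\ref{S5}, we compute their Pontryagin classes. In \S\,\ref{S6}, we put the reflection trick in the form we need. In \S\,\ref{S7}, we construct the aspherical manifolds.

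Unless stated otherwise, manifolds are smooth, compact and oriented. They may be disconnected, and corners created by gluing are rounded. We write $rX$ for the disjoint union of $r$ copies of $X$, and $-X$ for $X$ with the opposite orientation. A space is \emph{aspherical} if it has the homotopy type of a CW complex and each component has contractible universal covering. A map is \emph{$\pi_1$-injective} if it is so on every component. We put $S^1=\RR/\ZZ$.

\section{Scalar collapse}\label{S2}

In this section, we recall two sources of scalar collapsible manifolds. In \S\,\ref{S21}, we review the surgery theory of the Yamabe invariant. In \S\,\ref{S22}, we treat manifolds glued from products with a circle.

\subsection{The Yamabe invariant}\label{S21}

Let $X$ be closed and connected, of dimension $m\geqslant3$. Its Yamabe invariant $\sigma(X)$ is the supremum, over conformal classes, of the infimum of $\Vol^{(2-m)/m}\int\Sc$ in the class.

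The manifold $X$ is scalar collapsible if and only if $\sigma(X)\geqslant0$. Indeed, if $\Sc_g\geqslant-1$, then H\"older's inequality shows that the infimum in the conformal class of $g$ is at least $-\Vol(X,g)^{2/m}$. Conversely, if $\sigma(X)\geqslant0$, the solution of the Yamabe problem gives a unit volume metric with $\Sc\geqslant-\varepsilon^{2/m}$, and we rescale it to have volume $\varepsilon$.

\begin{lemma}\label{collapse}
The following statements hold.
\begin{enumerate}
\item If $X$ is scalar collapsible, for example a circle, then so is $X\times X'$ for every closed manifold $X'$.
\item Every closed simply connected manifold of dimension at least $5$ is scalar collapsible.
\item Let $W$ be a connected cobordism between closed manifolds $X_0$ and $X_1$ of dimension at least $5$, with $(W,X_1)$ $2$-connected. If $X_0$ is scalar collapsible, then so is $X_1$.
\end{enumerate}
\end{lemma}

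\begin{proof}
For (1), fix a metric on $X'$ with $\Sc\geqslant-1$, take product metrics, and multiply them by $2$. Statement (2) is Petean's theorem \cite{Pe} that such manifolds have $\sigma\geqslant0$.

In (3), by Wall's theorem \cite{Wa}, $W$ is obtained from $X_1\times[0,1]$ by attaching handles of index at least $3$. Dually, $X_1$ is obtained from $X_0$ by surgeries of codimension at least $3$. Such surgeries, including connected sums, preserve the condition that every component has $\sigma\geqslant0$. This is due to Petean-Yun \cite{PY}, see also Ammann-Dahl-Humbert \cite{ADH}.
\end{proof}

\subsection{Flip manifolds}\label{S22}

\begin{defi}
Let $A$ be a compact manifold whose boundary is identified with two copies of $S^1\times J$, where $J$ is closed. Glue the two copies of $S^1\times S^1\times J$ in $\pa(S^1\times A)$ by the map $(s,t,z)\mapsto(t,s,z)$. We call the result a \emph{flip manifold}.
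\end{defi}

The next lemma is a simple case of the collapsing constructions of Gromov \cite{Gr82} and Cheeger-Gromov \cite{CG}.

\begin{lemma}\label{flip}
A flip manifold is scalar collapsible, and its Pontryagin numbers vanish.
\end{lemma}

\begin{proof}
Fix a metric $g_J$ on $J$, and a metric on $A$ that is the product of an interval, the circle of length $1$, and $g_J$ near the boundary. For $\ell\geqslant3$, choose a smooth nondecreasing surjection $\psi\colon[0,\ell]\to[0,\ell-1]$ which is constant near both ends, satisfies $\psi(h)\geqslant h-1$, and has $\psi',\psi''$ bounded independently of $\ell$. Attach to each copy of $S^1\times J$ the collar $[0,\ell]\times S^1\times J$ with the metric
\begin{equation}
dh^2+e^{-2\psi(h)}dt^2+g_J .
\end{equation}
The curvature and the volume of the enlarged $A$ are bounded independently of $\ell$. Take its product with a circle of length $\delta=e^{1-\ell}$. The gluing map is now an isometry, so we obtain metrics with bounded sectional curvature and volume $O(\delta)$. The two claims follow from rescaling and from Chern-Weil theory.
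\end{proof}

\section{Model bundles and the proof of the main theorem}\label{S3}

In this section, we reduce Theorem \ref{main} to three propositions. In \S\,\ref{S31}, we define the model bundles. In \S\,\ref{S32}, we state the propositions. In \S\,\ref{S33}, we prove Theorem \ref{main} and Corollary \ref{cor}.

\subsection{Two commuting twists}\label{S31}

Let $B$ be a closed manifold of dimension $m-8$, and let $\xi\to B$ be an oriented Euclidean vector bundle of rank $3$. We identify $\xi_b\cup\{\infty\}$ with the unit sphere of $\xi_b\oplus\RR$ by stereographic projection. Let $\cF\to B$ be the bundle with fibres
\begin{equation}
\cF_b=(\xi_b\cup\{\infty\})\times(\xi_b\cup\{\infty\})\cong S^3\times S^3 .
\end{equation}
We write its points as $(x,y)$, and we set
\begin{equation}
U=\{|x|^2+|y|^2\leqslant1\},\qquad \Sigma=\pa U,\qquad \cF^\circ=\cF\setminus\mathrm{int}\,U .
\end{equation}

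Fix a smooth nondecreasing function $\theta\colon[0,\infty]\to[0,2\pi]$ that is $0$ on $[0,1/4]$ and $2\pi$ on $[1/2,\infty]$. Let $\rho(x)\in\mathrm{SO}(\xi_b)$ be the rotation through the angle $\theta(|x|)$ about the oriented axis $x$. It is the identity for $|x|\leqslant1/4$ and for $|x|\geqslant1/2$, so it is smooth in $x\in\xi_b\cup\{\infty\}$. Define orientation-preserving diffeomorphisms of $\cF$ by
\begin{equation}
\alpha(x,y)=(x,\rho(x)y),\qquad \beta(x,y)=(\rho(y)x,y).
\end{equation}
Both preserve $|x|$ and $|y|$. On $\cF^\circ$, the inequality $|y|\leqslant1/2$ implies $|x|\geqslant\sqrt3/2$. Therefore, on $\cF^\circ$,
\begin{equation}\label{supports}
\alpha=\id\ \text{ where }|x|\geqslant\tfrac12,\qquad \beta=\id\ \text{ where }|x|\leqslant\tfrac{\sqrt3}{2}.
\end{equation}
In particular, $\alpha$ and $\beta$ commute on $\cF^\circ$. Let $\bar\alpha$ be the homeomorphism of $\cF$ which equals $\alpha$ on $\cF^\circ$ and is given on $U$ by $\bar\alpha(hw)=h\,\alpha(w)$ for $w\in\Sigma$ and $0\leqslant h\leqslant1$. Define $\bar\beta$ in the same way. Then $\bar\alpha$ and $\bar\beta$ commute.

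Fix an integer $N\geqslant1$, and let $\ZZ^2$ act on $\RR^2\times\cF$ through the generators
\begin{equation}
(s,t,w)\mapsto(s+1,t,\bar\alpha^Nw),\qquad (s,t,w)\mapsto(s,t+1,\bar\beta^Nw).
\end{equation}
For an invariant subset $A\subseteq\cF$, put $[A]=(\RR^2\times A)/\ZZ^2$. We define
\begin{equation}
Z=[\cF],\qquad V=[U],\qquad P=[\cF^\circ],\qquad Y=[\Sigma].
\end{equation}
Then $Z=V\cup_YP$ is a closed oriented topological $m$-manifold, and there is a fibre bundle projection
\begin{equation}
\pi\colon Z\to T^2\times B,\qquad T^2=S^1_s\times S^1_t .
\end{equation}
The subscripts indicate the coordinates of the two circles. The restriction $\pi|_V$ is a disc bundle, and hence a homotopy equivalence.

The manifolds $P$ and $Y$ are smooth. So is $V\setminus V^0=Y\times(0,1]$, where $V^0=[\{x=y=0\}]$. A smooth structure on $V$ is \emph{admissible} if it agrees with this one near $Y$. It then makes $Z$ a smooth manifold.

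\begin{defi}
A \emph{model} consists of $B$, $\xi$, $N$, and an admissible smooth structure on $V$.
\end{defi}

A disjoint union of models with the same $N$ is a model. If $X'$ is a closed manifold, then replacing $B$ by $B\times X'$ and $V$ by $V\times X'$ gives a model with total space $Z\times X'$.

\subsection{Properties of the models}\label{S32}

\begin{prop}\label{P1}
For every $(B,\xi)$, there is $N_0\geqslant1$ such that $V$ has an admissible smooth structure whenever $N_0$ divides $N$.
\end{prop}

For $k\geqslant2$, take $B=T^{4k-8}$ and $\xi=\mathcal L\oplus\RR$, where $\mathcal L$ is a complex line bundle whose first Chern class is the standard symplectic class. For $k=2$, $B$ is a point. Since $p_1(\xi)=c_1(\mathcal L)^2$, we have
\begin{equation}\label{nonzero}
\big\langle p_1(\xi)^{k-2},[B]\big\rangle\neq0 .
\end{equation}
We denote by $Z_k$ the total space of a model with this $(B,\xi)$. Let $s_k$ be the characteristic number given by the sum of the $k$-th powers of the Pontryagin roots.

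\begin{prop}\label{P2}
The $4k$-manifold $Z_k$ is scalar collapsible, $\sign(Z_k)=0$, and $s_k(Z_k)\neq0$.
\end{prop}

\begin{prop}\label{P3}
Consider a model in which $B$ is nonempty and aspherical. There are an integer $r\geqslant1$, a flip manifold $M_0$, and a closed connected aspherical manifold $M$ such that
\begin{enumerate}
\item there is an oriented cobordism $W$ from $M_0\sqcup rZ$ to $M$ with $(W,M)$ $2$-connected,
\item $M$ has an amenable open cover of multiplicity at most $m$.
\end{enumerate}
\end{prop}

Propositions \ref{P1} and \ref{P2} are proved in \S\,\ref{S4} and \S\,\ref{S5}. Proposition \ref{P3} is proved in \S\,\ref{S7}.

\subsection{Proof of the main results}\label{S33}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{P1}, we can choose models $Z_2,\ldots,Z_k$ with a common $N$. By Proposition \ref{P2} and Thom's theorem \cite[\S\S\,16, 18]{MS}, the classes of $\mathbb{CP}^2,Z_2,\ldots,Z_k$ are polynomial generators of $\Omega_*^{\mathrm{SO}}\otimes\QQ$ in degrees up to $m$. The signature is a ring homomorphism that sends $\mathbb{CP}^2$ to $1$ and each $Z_j$ to $0$. Its kernel in degree $m$ thus lies in the ideal generated by the $Z_j$. Clearing denominators, we find an integer $d\geqslant1$ and closed manifolds $X_j$ of dimension $m-4j$ with
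\begin{equation}\label{sum}
d\,[X]=\sum_{j=2}^k[Z_j\times X_j]\quad\text{in }\Omega_m^{\mathrm{SO}}\otimes\QQ .
\end{equation}

By hyperbolization, every closed oriented smooth manifold has the same Pontryagin numbers as a closed oriented smooth aspherical manifold, see Davis-Januszkiewicz \cite{DJ} and Ontaneda \cite{On}. So we may take every $X_j$ aspherical. Adding $T^{m-8}\sqcup-T^{m-8}$ to $X_2$, we may also assume that $X_2$ is nonempty.

Now $Z=\bigsqcup_jZ_j\times X_j$ is the total space of a model over the nonempty aspherical manifold $B=\bigsqcup_jT^{4j-8}\times X_j$. It is scalar collapsible by Proposition \ref{P2} and Lemma \ref{collapse}(1). Let $r$, $M_0$ and $M$ be given by Proposition \ref{P3}. By Lemma \ref{flip} and \eqref{sum},
\begin{equation}
p_I(M)=p_I(M_0)+r\,p_I(Z)=rd\,p_I(X).
\end{equation}
By Lemmas \ref{flip} and \ref{collapse}(3), $M$ is scalar collapsible. The cover is given by Proposition \ref{P3}(2).
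\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Since $\varphi$ is not a multiple of the signature, there is $X$ with $\sign(X)=0$ and $\varphi(X)\neq0$. Apply Theorem \ref{main} to a disjoint union of sufficiently many copies of $X$.

The Pontryagin numbers are linearly independent, and both $p_k$ and $p_1^k$ have nonzero coefficients in Hirzebruch's polynomial $L_k$. So no $p_I$ is a multiple of the signature when $k\geqslant2$. Finally, $\widehat A$ is nonzero on $(\mathbb{CP}^2)^k$, but it vanishes on $\mathbb{HP}^2\times(\mathbb{CP}^2)^{k-2}$, which has signature $1$.
\end{proof}

\section{Smoothing and collapsing the models}\label{S4}

In this section, we study the smooth manifold $Z$. In \S\,\ref{S41}, we prove Proposition \ref{P1} by passing to finite coverings, as in the classical theory of homotopy tori. In \S\,\ref{S42}, we prove that $Z_k$ is scalar collapsible.

\subsection{Admissible smooth structures}\label{S41}

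We use two facts from smoothing theory \cite[Essays IV, V]{KS}, \cite{KM}. First, in dimension at least $5$, a smooth structure given near a closed subset of a topological manifold extends to the whole manifold if the corresponding lift of the stable tangent microbundle from $B\mathrm{STop}$ to $B\mathrm{SO}$ extends. Second, the fibre $\mathrm{Top}/\mathrm O$ is simply connected and its homotopy groups $\Pi_j$ are finite.

\begin{proof}[Proof of Proposition \ref{P1}]
Write $V_N$ and $Y_N$ to show the dependence on $N$. For $d\geqslant1$, the formula $(s,t,w)\mapsto(ds,dt,w)$ defines a covering $V_{dN}\to V_N$. It is the pullback of the covering $(s,t,b)\mapsto(ds,dt,b)$ of $T^2\times B$.

Let $A_N\subset V_N$ be the union of $Y_N$ and the copy of $U$ over $\{0\}\times B$. If $D\subset T^2$ is a small open disc around $0$, the part of $V_N$ over $D\times B$ is $D\times U$. Its product smooth structure agrees with that of $V_N\setminus V^0$ on the overlap. This gives a smooth structure near $A_N$, and hence a lift to $B\mathrm{SO}$ over $A_N$. The covering $V_{dN}\to V_N$ maps $A_{dN}$ into $A_N$ and respects these structures.

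We extend the lift one stage of the Moore-Postnikov tower of $B\mathrm{SO}\to B\mathrm{STop}$ at a time. The obstruction at the stage $j$ lies in
\begin{equation}\label{obstruction}
\begin{split}
H^{j+1}(V_N,A_N;\Pi_j)&\cong H^{j-5}\big(T^2\times B,\{0\}\times B;\Pi_j\big)\\
&\cong\big(H^1(T^2;\ZZ)\otimes H^{j-6}(B;\Pi_j)\big)\oplus\big(H^2(T^2;\ZZ)\otimes H^{j-7}(B;\Pi_j)\big).
\end{split}
\end{equation}
Here we used the Thom isomorphism for the oriented $D^6$-bundle $V_N$, and the K\"unneth formula. Pullback to $V_{dN}$ multiplies the first summand by $d$ and the second by $d^2$. So for $d=|\Pi_j|$, the pulled back partial lift passes the stage $j$.

Only the stages $j<m$ matter. Starting from $N=1$, we obtain an admissible smooth structure on $V_{N_0}$, where $N_0=\prod_{j<m}|\Pi_j|$. It pulls back to one on $V_N$ whenever $N_0$ divides $N$.
\end{proof}

\subsection{Scalar collapse of $Z_k$}\label{S42}

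\begin{lemma}\label{Zcollapse}
The manifold $Z_k$ is scalar collapsible.
\end{lemma}

\begin{proof}
Here $T^2\times B$ is a torus $T^q$, and the fibre of $\pi$ is $2$-connected. Thus $\pi$ induces isomorphisms on $\pi_1$ and on $H^2(\,\cdot\,;\ZZ/2)$. The section $[\{x=y=\infty\}]$ lies in $P$, and $\alpha$ and $\beta$ are the identity near it. Its normal bundle is $\xi\oplus\xi$, which has $w_2=0$. Hence $Z_k$ is spin.

By the K\"unneth formula for spin bordism, $(Z_k,\pi)$ is spin bordant over $T^q$ to a disjoint union $X_0$ of products of a coordinate subtorus with a closed spin manifold. After surgery, the term in which the subtorus is a point is connected and simply connected. So $X_0$ is scalar collapsible by Lemma \ref{collapse}(1) and (2).

Let $W$ be such a bordism. By surgeries on spheres of dimensions $0$, $1$ and $2$ in its interior, we can make $W$ connected, with $\pi_1(W)\cong\pi_1(T^q)$ and $\pi_2(W)=0$. This is possible because $W$ is spin, $\dim W\geqslant9$, and the ring $\ZZ[\ZZ^q]$ is Noetherian. Then $(W,Z_k)$ is $2$-connected, and Lemma \ref{collapse}(3) applies.
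\end{proof}

\section{Pontryagin class computation}\label{S5}

In this section, we complete the proof of Proposition \ref{P2}. In \S\,\ref{S51}, we describe the cohomology of $Z=Z_k$ and the constraint imposed by the signature theorem. In \S\,\ref{S52}, we compute the tangent bundle along two submanifolds of $P$. In \S\,\ref{S53}, we combine these to find the $L$-class.

Cohomology has rational coefficients. We use that rational Pontryagin classes are defined for topological manifolds, agree with the usual ones on smooth manifolds, and satisfy the signature theorem \cite{KS}. Put $Q=T^2\times B$, which is a torus, and let $\tau_1,\tau_2\in H^1(Q)$ be the classes of $ds$ and $dt$.

\subsection{Cohomology and signatures}\label{S51}

The submanifolds
\begin{equation}
C_1=[\{y=\infty\}],\qquad C_2=[\{x=\infty\}]
\end{equation}
of $P$ are $S^3$-bundles over $Q$, and they meet transversally in a section. Let $u_1,u_2\in H^3(Z)$ be the Poincar\'e duals of $C_2$ and $C_1$, in this order. They have odd degree, so $u_1^2=u_2^2=0$. By the Leray-Hirsch theorem, $H^*(Z)$ is a free $H^*(Q)$-module with basis $1,u_1,u_2,u_1u_2$.

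The rational Euler class of a bundle of rank $3$ is zero. Hence $u_2|_{C_1}=0$ and $u_1|_{C_2}=0$. Moreover, $1,u_i$ is a basis of $H^*(C_i)$ over $H^*(Q)$. So a class on $Z$ is determined, up to its $u_1u_2$-term, by its restrictions to $C_1$ and $C_2$.

\begin{lemma}\label{signature}
We have $\sign(Z)=0$, and the $u_1u_2$-term of the total $L$-class $L(Z)$ is zero.
\end{lemma}

\begin{proof}
Let $T'\subseteq Q$ be a coordinate subtorus, possibly a point or $Q$ itself, and put $Z'=\pi^{-1}(T')$. Then $H^*(Z')$ is free over $H^*(T')$ with the same basis. The ideal generated by $u_1$ is a graded isotropic subspace of half the total dimension. Therefore $\sign(Z')=0$.

The submanifold $Z'$ has a product neighborhood in $Z$, so $L(Z')=L(Z)|_{Z'}$. If $c\,u_1u_2$ is the term in question, the signature theorem gives $\langle c,[T']\rangle=0$. The classes $[T']$ span $H_*(Q)$, so $c=0$.
\end{proof}

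\subsection{Normal bundles}\label{S52}

Put $z=p_1(\xi)$, and let $\eta_i$ be the normal bundle of $C_i$, which has rank $3$.

\begin{lemma}\label{normal}
The bundle $TC_i$ is stably isomorphic to the pullback of $\xi$, and
\begin{equation}
p_1(\eta_i)=z+a_i|_{C_i},\qquad\text{where }a_i=\pm4N\,\tau_iu_i .
\end{equation}
\end{lemma}

\begin{proof}
By symmetry, it suffices to treat $i=1$. Let $S$ be the unit sphere bundle of $\xi\oplus\RR$ over $B$. Near $\{y=\infty\}$, the map $\beta$ is the identity, while $\alpha$ fixes $\{y=\infty\}$ and rotates its normal space at $x$ by $\rho(x)$. Thus $C_1=T^2\times S$, and the first claim follows since $Q$ is parallelizable.

The bundle $\eta_1$ comes from $S^1_s\times S$, where it is the mapping torus of the automorphism $\rho^N$ of the pullback of $\xi$. It agrees with the pullback of $\xi$ on $\{s=0\}$ and on $\{x=\infty\}$. We have
\begin{equation}
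H^4(S^1_s\times S)=H^4(B)\oplus\tau_1H^3(B)\oplus H^1(B)u_1\oplus\QQ\,\tau_1u_1,
\end{equation}
and these two restrictions detect the first three summands. So $p_1(\eta_1)-z$ is a multiple of $\tau_1u_1$.

To find the multiple, restrict to $S^1\times S^3$ over a point of $B$. There $\eta_1$ is pulled back, by the collapse map to $S^4$, from the bundle with clutching function $\rho^N$. The map $\rho$ lifts to the map
\begin{equation}
x\mapsto\exp\Big(\frac{\theta(|x|)}{2}\,\frac{x}{|x|}\Big)
\end{equation}
into the unit quaternions, which has degree $\pm1$. So $\rho$ generates $\pi_3(\mathrm{SO}(3))$. The corresponding bundle over $S^4$ has $p_1=\pm4$, and the one defined by $\rho^N$ has $p_1=\pm4N$.
\end{proof}

\subsection{The $L$-class}\label{S53}

Consider the power series
\begin{equation}
\lambda(w)=\log\frac{\sqrt w}{\tanh\sqrt w}=\sum_{j\geqslant1}\lambda_jw^j .
\end{equation}
The class $\log L$ is additive for Whitney sums, and its component of degree $4k$ on $Z$ evaluates to $\lambda_ks_k(Z)$. On a bundle of rank $3$, it equals $\lambda(p_1)$.

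\begin{proof}[Proof of Proposition \ref{P2}]
By Lemmas \ref{Zcollapse} and \ref{signature}, it remains to show that $s_k(Z)\neq0$. Since $a_i^2=0$, Lemma \ref{normal} gives
\begin{equation}
\log L(Z)|_{C_i}=\lambda(z)+\lambda(z+a_i)=2\lambda(z)+\lambda'(z)a_i .
\end{equation}
Therefore
\begin{equation}\label{logL}
\log L(Z)=2\lambda(z)+\lambda'(z)(a_1+a_2)+e,\qquad e\in H^*(Q)\,u_1u_2 .
\end{equation}
We have $e^2=ea_1=ea_2=0$, so exponentiation gives
\begin{equation}
L(Z)=\exp(2\lambda(z))\Big(1+\lambda'(z)(a_1+a_2)+\lambda'(z)^2a_1a_2+e\Big).
\end{equation}
By Lemma \ref{signature}, $e=-\lambda'(z)^2a_1a_2$. Only this term of \eqref{logL} has a component of top degree. If $\gamma_j$ denotes the coefficient of $w^j$ in $\lambda'(w)^2$, we conclude that
\begin{equation}\label{sk}
\lambda_k\,s_k(Z)=\pm16N^2\,\gamma_{k-2}\,\big\langle z^{k-2},[B]\big\rangle .
\end{equation}

The product formulas for $\cosh$ and $\sinh$ give
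\begin{equation}
\lambda'(w)=\sum_{j\geqslant0}(-1)^jb_jw^j,\qquad b_j=\sum_{n\geqslant1}\Big(\big((n-\tfrac12)\pi\big)^{-2j-2}-(n\pi)^{-2j-2}\Big)>0 .
\end{equation}
Hence $\gamma_j=(-1)^j\sum_{i=0}^jb_ib_{j-i}\neq0$. By \eqref{nonzero} and \eqref{sk}, $s_k(Z)\neq0$.
\end{proof}

\begin{remark}
For $k=2$, we find $p_1(Z)=a_1+a_2$, so that $p_1^2(Z)=\pm32N^2$ and $\widehat A(Z)=\pm N^2/28$. Since $Z$ is spin, a smooth structure can exist only if $28$ divides $N^2$. This matches the order of the group of homotopy $7$-spheres, and shows that the coverings in \S\,\ref{S41} are needed.
\end{remark}

\section{Absorbing manifolds}\label{S6}

In this section, we construct manifolds that become aspherical when any aspherical space is attached to their boundary. In \S\,\ref{S61}, we give the definition. In \S\,\ref{S62}, we obtain such manifolds from the reflection trick of Davis \cite{Da83}.

\subsection{Definition}\label{S61}

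We use Whitehead's theorem in the following form, see \cite[\S\,1.B]{Ha}. If $K'\leftarrow K_0\to K''$ are $\pi_1$-injective maps of aspherical spaces, then their homotopy pushout is aspherical, and $K'$ and $K''$ are $\pi_1$-injective in it.

\begin{defi}
A compact manifold $R$ is \emph{absorbing} if, for every aspherical space $K$ and every map $f\colon\pa R\to K$, the adjunction space $R\cup_fK$ is aspherical and $K\to R\cup_fK$ is $\pi_1$-injective.
\end{defi}

Neither $R$ nor $\pa R$ is required to be aspherical, and $f$ need not be $\pi_1$-injective. A disjoint union of absorbing manifolds is absorbing, since they can be attached one at a time.

\subsection{The reflection trick}\label{S62}

\begin{prop}\label{absorb}
Let $X$ be a nonempty closed manifold of positive dimension that has an orientation-reversing self-diffeomorphism. Then there are $r\geqslant1$ and a connected absorbing manifold $R$ with $\pa R\cong rX$ as oriented manifolds.
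\end{prop}

\begin{proof}
Attach $1$-handles to $X\times[0,1]$ along $X\times\{1\}$ to obtain a connected oriented manifold $C$ with boundary $X\sqcup X'$. It deformation retracts onto the union of $X$ and finitely many arcs. Choose a smooth triangulation of $X'$ that is a flag complex, for example a barycentric subdivision. Let $\mathcal S$ be its set of vertices, and let $X_i'$ be the dual cell of $i\in\mathcal S$. A nonempty family of dual cells has a common point exactly when its vertices span a simplex. In that case, both its intersection and its union are contractible.

Let $E=(\ZZ/2)^{\mathcal S}$, with basis $(e_i)$, and put
\begin{equation}
R=(E\times C)/\!\sim,\qquad (e,x)\sim(e+e_i,x)\ \text{ for }x\in X_i' .
\end{equation}
The dual cells give $C$ the structure of a smooth manifold with corners, and $R$ is a connected smooth manifold with boundary $E\times X$, see \cite[\S\,17]{Da83} and \cite[\S\,11.1]{Da08}. We orient it by giving $\{e\}\times C$ the sign $(-1)^{|e|}$, where $|e|$ is the number of nonzero coordinates of $e$. Each $\{e\}\times X$ is then a copy of $X$ or $-X$. Since $X\cong-X$, we get $\pa R\cong|E|\,X$.

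Let $K$ be aspherical and $f\colon\pa R\to K$ a map. Suppose first that $f$ is a bijection on sets of components. Let $K_e$ be the union of the components of $K$ that meet $f(\{e\}\times X)$. Then $R\cup_fK$ is the union of the chambers $C_e=C\cup K_e$. Each $C_e$ is homotopy equivalent to $K_e$ with arcs attached. So it is connected and aspherical, and $K_e\to C_e$ is $\pi_1$-injective.

Let $\mathcal W$ be the right-angled Coxeter group with generators $s_i$, $i\in\mathcal S$, in which $s_i$ and $s_j$ commute when $i$ and $j$ are adjacent. Denote by $w\mapsto\bar w$ its natural map onto $E$. Form a space $\mathcal U$ from the chambers $\{w\}\times C_{\bar w}$, $w\in\mathcal W$, by gluing the chambers of $w$ and $ws_i$ along $X_i'$. The subgroups of $\mathcal W$ generated by simplices inject into $E$. So the kernel of $\mathcal W\to E$ acts freely on $\mathcal U$, and $\mathcal U\to R\cup_fK$ is a covering.

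Order the elements of $\mathcal W$ by nondecreasing word length. The chamber of $w\neq1$ meets the union of the earlier chambers in the union of those $X_i'$ for which $ws_i$ is shorter than $w$. These $s_i$ generate a nontrivial finite group \cite[\S\S\,4.7, 8.1]{Da08}. By the flag condition, the corresponding vertices span a simplex, so the intersection is contractible. Hence each finite initial union of chambers is homotopy equivalent to a wedge of these chambers. It follows that $\mathcal U$ is aspherical and that every chamber is $\pi_1$-injective in it. The same is then true of $R\cup_fK$.

For general $f$, take for each component of $\pa R$ a separate copy of the component of $K$ to which it maps. Let $K_0$ be the disjoint union of these copies. Then $R\cup_fK$ is the homotopy pushout of $R\cup K_0\leftarrow K_0\to K$. The first case and Whitehead's theorem complete the proof.
\end{proof}

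\section{Construction of the aspherical manifolds}\label{S7}

In this section, we prove Proposition \ref{P3}. We fix a model with $B$ nonempty and aspherical. In \S\,\ref{S71}, we decompose $Y=\pa V$. In \S\,\ref{S72}, we construct $M$. In \S\,\ref{S73}, we prove that it is aspherical. In \S\,\ref{S74}, we construct $M_0$ and the cobordism. In \S\,\ref{S75}, we find the amenable cover.

\subsection{The boundary of $V$}\label{S71}

Put $\II=[\frac35,\frac45]$ and
\begin{equation}
\Sigma_1=\Sigma\cap\{|x|\leqslant\tfrac35\},\qquad \Sigma_2=\Sigma\cap\{|x|\geqslant\tfrac45\}.
\end{equation}
Let $H\to B$ be the $S^2\times S^2$-bundle of pairs of unit vectors in $\xi$. The part of $\Sigma$ between $\Sigma_1$ and $\Sigma_2$ is identified with $H\times\II$ by $(x,y)\mapsto(x/|x|,y/|y|,|x|)$.

By \eqref{supports}, $\beta$ is the identity on $\Sigma_1$, $\alpha$ is the identity on $\Sigma_2$, and both are the identity near $H\times\II$. Therefore
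\begin{equation}\label{Ydec}
Y=(S^1_t\times Y_1)\ \cup\ (T^2\times H\times\II)\ \cup\ (S^1_s\times Y_2).
\end{equation}
Here $Y_1$ and $Y_2$ are the mapping tori of $\alpha^N|_{\Sigma_1}$ and $\beta^N|_{\Sigma_2}$, so that
\begin{equation}
\pa Y_1=S^1_s\times H,\qquad \pa Y_2=S^1_t\times H .
\end{equation}

Consider the commuting involutions
\begin{equation}
\iota_1(x,y)=(x,-y),\qquad \iota_2(x,y)=(-x,y).
\end{equation}
Since $\xi$ has odd rank, they reverse the orientations of $\Sigma$ and $H$. The involution $\iota_1$ commutes with $\alpha$, and $\iota_2$ commutes with $\beta$. So $\iota_i$ induces an orientation-reversing diffeomorphism of $Y_i$, equal to $\id\times\iota_i$ on the boundary.

\subsection{Two reflection steps}\label{S72}

\begin{lemma}\label{G}
There is an absorbing manifold $G$ with $\pa G=r_1H$, for some $r_1\geqslant1$, such that every component of $G$ has nonempty boundary and the following holds. For $i=1,2$, there is an orientation-reversing diffeomorphism $\widehat\iota_i$ of $G$ which permutes the $r_1$ copies of $H$ and maps each of them to its image by $\iota_i$.
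\end{lemma}

\begin{proof}
By Proposition \ref{absorb}, there are a connected absorbing manifold $G_0$ and an orientation-preserving diffeomorphism $j\colon r_0H\to\pa G_0$. Let $\Gamma=\{1,\iota_1,\iota_2,\iota_1\iota_2\}$ act on each copy of $H$. For $\gamma\in\Gamma$, let $G_\gamma$ be a copy of $G_0$ if $\gamma$ preserves the orientation of $H$, and a copy of $-G_0$ otherwise. Identify $r_0H$ with $\pa G_\gamma$ by the orientation-preserving map $j\circ\gamma$.

Put $G=\bigsqcup_\gamma G_\gamma$, and let $\widehat\iota_i$ be the identity map $G_\gamma\to G_{\iota_i\gamma}$ on each summand. It reverses orientation. On the boundary, it reads $(j\iota_i\gamma)^{-1}(j\gamma)=\iota_i$.
\end{proof}

Take $r_1$ copies of $V$, all with the orientation of $Z$. Attach $T^2\times G\times\II$ to them, by identifying $T^2\times\pa G\times\II$ with the middle pieces in \eqref{Ydec}. All these identifications have the same sign. So we obtain an oriented manifold
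\begin{equation}
V^+=r_1V\cup(T^2\times G\times\II).
\end{equation}
Its corners are products of $T^2\times H$ with planar corners, and we round them as such. Then
\begin{equation}
\pa V^+=(S^1_t\times Y_1^+)\sqcup(S^1_s\times Y_2^+),
\end{equation}
where $Y_1^+$ and $Y_2^+$ are the closed manifolds
\begin{equation}
Y_1^+=r_1Y_1\cup(S^1_s\times G),\qquad Y_2^+=r_1Y_2\cup(S^1_t\times G).
\end{equation}

Apply $\id\times\widehat\iota_i$ on $S^1\times G$. On $r_1Y_i$, apply $\iota_i$ together with the permutation of the copies given by $\widehat\iota_i$. These maps fit together to an orientation-reversing diffeomorphism of $Y_i^+$. Thus $Y^+=Y_1^+\sqcup Y_2^+$, oriented so that $\pa V^+=S^1\times Y^+$, satisfies the hypothesis of Proposition \ref{absorb}.

Let $R$ be a connected absorbing manifold with $\pa R=r_2Y^+$. We define
\begin{equation}\label{defM}
M=r_2V^+\cup(S^1\times R),
\end{equation}
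glued along the common boundary $r_2(S^1\times Y^+)$. The circle of $S^1\times R$ is matched with $S^1_t$ along each $Y_1^+$, and with $S^1_s$ along each $Y_2^+$.

The manifold $M$ is closed and oriented. It is connected, because $R$ is connected and every component of $V^+$ has nonempty boundary. It contains $r=r_1r_2$ disjoint copies of $V$, all with the same orientation.

\subsection{Asphericity}\label{S73}

\begin{lemma}\label{asph}
The manifold $M$ is aspherical.
\end{lemma}

\begin{proof}
Let $\widehat G=G\cup r_1B$, where each copy of $H$ is attached to its own copy of $B$ by the bundle projection. Since $G$ is absorbing, $\widehat G$ is aspherical. The maps $\pi\colon V\to T^2\times B$ and the projection $T^2\times G\times\II\to T^2\times G$ fit together to a map
\begin{equation}
\pi^+\colon V^+\to T^2\times\widehat G .
\end{equation}
It is induced by homotopy equivalences on the two pieces of $V^+$ and on their intersection $T^2\times\pa G\times\II$. By the gluing theorem for adjunction spaces, it is a homotopy equivalence.

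Put $K_1=S^1_s\times\widehat G$ and $K_2=S^1_t\times\widehat G$. On $S^1_t\times Y_1^+$, the map $\pi^+$ is the product of the identity of $S^1_t$ with a map $f_1\colon Y_1^+\to K_1$. On $S^1_s\times Y_2^+$, it is the product of the identity of $S^1_s$ with a map $f_2\colon Y_2^+\to K_2$. So with $K=K_1\sqcup K_2$ and $f=f_1\sqcup f_2$, the restriction of $\pi^+$ to the boundary factors as
\begin{equation}
S^1\times Y^+\xrightarrow{\ \id\times f\ }S^1\times K\xrightarrow{\ \phi\ }T^2\times\widehat G,
\end{equation}
where $\phi$ maps each $S^1\times K_i$ homeomorphically onto $T^2\times\widehat G$.

Let $\widehat R=R\cup r_2K$, where each copy of $Y^+$ is attached by $f$. Since $R$ is absorbing, $\widehat R$ is aspherical and $r_2K\to\widehat R$ is $\pi_1$-injective. Replacing each $V^+$ in \eqref{defM} by $T^2\times\widehat G$, we see that $M$ is homotopy equivalent to the pushout of
\begin{equation}
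S^1\times\widehat R\ \longleftarrow\ r_2(S^1\times K)\ \xrightarrow{\ \phi\ }\ r_2(T^2\times\widehat G).
\end{equation}
The left arrow is a cofibration, so this is a homotopy pushout. The three spaces are aspherical and both arrows are $\pi_1$-injective. Whitehead's theorem finishes the proof.
\end{proof}

\subsection{The cobordism}\label{S74}

As $Z=V\cup P$ is oriented, $V$ and $-P$ have the same oriented boundary. Let $M_0$ be obtained from $M$ by replacing each of the $r$ copies of $V$ with $-P$.

\begin{lemma}\label{M0}
The manifold $M_0$ is a flip manifold.
\end{lemma}

\begin{proof}
The hypersurface $H'=\cF^\circ\cap\{|x|=\frac7{10}\}$ is transverse to $\Sigma$, and its boundary is $H\times\{\frac7{10}\}$. By \eqref{supports}, it cuts $\cF^\circ$ into a part on which $\beta$ is the identity and a part on which $\alpha$ is the identity. Both maps are the identity near $H'$.

Let $P^+=r_1(-P)\cup(T^2\times G\times\II)$ be the result of making the replacement in $V^+$, and consider the closed manifold
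\begin{equation}
J=r_1H'\cup\big(G\times\{\tfrac7{10}\}\big).
\end{equation}
The hypersurface $T^2\times J$ cuts $P^+$ into two products $S^1_t\times A_1$ and $S^1_s\times A_2$, where
\begin{equation}
\pa A_1=Y_1^+\sqcup(S^1_s\times J),\qquad \pa A_2=Y_2^+\sqcup(S^1_t\times J).
\end{equation}
Hence $M_0$, cut along $r_2(T^2\times J)$, is $S^1\times A$ with $A=R\cup r_2(A_1\sqcup A_2)$. The distinguished circle is $S^1_t$ on one side of the cut and $S^1_s$ on the other. So the gluing map exchanges the two circles and is the identity on $r_2J$.
\end{proof}

\begin{lemma}\label{W}
There is an oriented cobordism $W$ from $M_0\sqcup rZ$ to $M$ such that $(W,M)$ is $2$-connected.
\end{lemma}

\begin{proof}
In the top end of $(M_0\sqcup rZ)\times[0,1]$, identify the $r$ copies of $-P$ in $M_0$ with the copies of $P$ in $rZ$. This gives an oriented cobordism $W$. Its new top end consists of $M_0$ with each $-P$ replaced by $V$, which is $M$.

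Relative to $M$, the manifold $W$ is homotopy equivalent to $M\cup_{rY}rP$. The pair $(P,Y)$ is a fibre bundle pair over $T^2\times B$ with fibre $(S^3\times S^3\setminus\mathrm{int}\,D^6,S^5)$, and this fibre pair is $2$-connected. So $P$ is obtained from $Y$, up to homotopy, by attaching cells of dimension at least $3$. The same is then true of $W$ and $M$.
\end{proof}

\subsection{The amenable cover}\label{S75}

\begin{lemma}\label{cover}
The manifold $M$ has an open cover of multiplicity at most $m$ by sets whose fundamental groups have abelian image in $\pi_1(M)$.
\end{lemma}

\begin{proof}
Let $\mathcal O=R\cup r_2\widehat G$, where each copy of $Y^+$ is attached by $f$ followed by the projection $K\to\widehat G$. The projection $S^1\times R\to R$ and the maps $V^+\to T^2\times\widehat G\to\widehat G$ define a continuous map $q\colon M\to\mathcal O$.

The space $\mathcal O$ is compact and metrizable. It is the union of the interior of $R$, of copies of the interior of $G$, and of copies of $B$. These are manifolds of dimension at most $m-1$. By the countable sum theorem, $\mathcal O$ has covering dimension at most $m-1$.

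Over these three kinds of points, the fibre of $q$ is, respectively, a circle, a copy of $T^2\times\II$, and a $D^6$-bundle over $T^2$. So each fibre is a compact connected topological manifold with abelian fundamental group. Since the fibre and $M$ are absolute neighborhood retracts, the fibre has a neighborhood whose inclusion into $M$ is homotopic to a map into the fibre. As $q$ is a closed map, this neighborhood contains the preimage of an open neighborhood of the given point of $\mathcal O$.

These open sets cover $\mathcal O$. Choose an open refinement of multiplicity at most $m$, and pull it back by $q$.
\end{proof}

Lemmas \ref{asph}, \ref{M0}, \ref{W} and \ref{cover} prove Proposition \ref{P3}. This completes the proof of Theorem \ref{main}.

\end{document}
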